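\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

\title[Sharp Conditions for Hessian Quotient Equations]
{Sharp Conditions for the Interior $C^2$ Estimate for Hessian Quotient Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove the interior $C^2$ estimate for all admissible solutions of
$(\sigma_k/\sigma_l)^{1/(k-l)}(D^2u)=f(x,u,Du)>0$, where $l\geq1$ and
$k-l\in\{1,2\}$, when $f$ is convex in the gradient and Lipschitz, or only
log-Lipschitz. No convexity or semiconvexity of $u$ is assumed. More
precisely, a H\"older modulus of continuity $\omega$ for $f$ gives the
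estimate if and only if $\int_0^1dt/\omega(t)=\infty$, and a smooth
right-hand side $f(Du)$ gives the estimate if and only if it is convex.
The proof combines an increment inequality on the whole G\aa rding cone
with a three-point maximum principle.
\end{abstract}

\maketitle

\section{Introduction}

Whether the Hessian of a solution is controlled in the interior by its
gradient is a basic question for the Hessian quotient equation
\begin{equation}
F(D^2u):=\left(\frac{\sigma_k}{\sigma_l}\right)^{\frac1{k-l}}(D^2u)
=f(x,u,Du),\qquad 1\leq l<k\leq n. \label{eq}
\end{equation}
Lu \cite{Lu} showed that the answer is negative for $k-l\geq3$. For $k=n$
and $k-l\leq2$, he obtained the estimate for convex solutions, using a
concavity inequality of Guan and Sroka \cite{GS}. For general $k$, Lu and
Tsai \cite{LuTsai} reduced the convex case with $f=f(x,u)\in C^{1,1}$ to
a similar inequality. Tsai \cite{Tsai} proved that inequality for $l=k-1$,
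and Li and Wu \cite{LiWu1} proved a version of it for $l=k-1,k-2$.

The convexity of $u$ has since been relaxed. Dong and Zhang \cite{DZ}
treated semiconvex admissible solutions with $f(x,u)\in C^2$. For
\emph{constant} $f$, the estimate for all admissible solutions was proved
by Wu \cite{Wu} when $2k>n$, and in general by Qiu and Yan \cite{QY} and
by Li and Wu \cite{LiWu3}. The last two papers build on the work of Li and
Wu \cite{LiWu2} on $\sigma_2(D^2u)=1$.

Less is known for other right-hand sides. Admissible solutions with
variable $f$ were studied for particular quotients in dimensions three and
four by Zhou \cite{Zhou1} and by Jiao and Sui \cite{JS}. Ji and Liang
\cite{JL} allowed Lipschitz $f$ for semiconvex solutions of the
$\sigma_2/\sigma_1$ equation. Fung \cite{Fung} allowed dependence on $Du$
for convex solutions, with $f\in C^{1,1}$ and under conditions that
require $\log f$ to be convex in the gradient. He also showed that some
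condition on this dependence is needed.

In this paper we determine the conditions on $f$ under which the estimate
holds for all admissible solutions. Throughout, we assume
\begin{equation*}
1\leq l<k\leq n,\qquad k-l\in\{1,2\}.
\end{equation*}
A function $u\in C^2$ is \emph{admissible} if $\sigma_j(D^2u)>0$ for
$1\leq j\leq k$. A \emph{modulus} is a continuous, concave, nondecreasing
function $\omega$ on $[0,\infty)$ that vanishes exactly at $0$. We call it
a \emph{H\"older modulus} if $\omega(t)\leq C_0t^\alpha$ on $[0,1]$ for
some $C_0>0$ and $\alpha\in(0,1]$. We say that $f$ has modulus $\omega$ if
\[
|f(x,u,p)-f(x',u',p')|\leq\omega(|x-x'|+|u-u'|+|p-p'|).
\]
The relevant threshold is the Osgood condition
\begin{equation}
\int_0^1\frac{dt}{\omega(t)}=\infty. \label{osgood}
\end{equation}

\begin{theo}
\label{main} Let $\omega$ be a H\"older modulus satisfying \eqref{osgood},
and let $m>0$, $M\geq1$. Let $u\in C^2(B_1)$ be an admissible solution of
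\eqref{eq} with $|Du|\leq M$. Suppose that, on
$B_1\times u(B_1)\times\overline B_M$, the function $f$ satisfies
$f\geq m$, has modulus $\omega$, and is convex in $p$. Then
\begin{equation}
|D^2u(0)|\leq C(n,m,M,\omega). \label{est}
\end{equation}
If $f=f(x)$ has Lipschitz constant $L$, then
\begin{equation}
|D^2u(0)|\leq\exp\big(C(n,m)\,M(M+L)\big). \label{exp}
\end{equation}
\end{theo}

Neither \eqref{osgood} nor the convexity in $p$ can be weakened, even for
convex solutions.

\begin{theo}
\label{sharp} The following statements hold.
\begin{enumerate}
\item \label{sharp1} Let $\omega$ be a modulus for which \eqref{osgood}
fails. There are smooth convex admissible functions $u_j$, bounded in
$C^1(B_1)$, such that the functions $f_j(x)=F(D^2u_j(x))$ have modulus
$\omega$ and lie between two fixed positive constants, while
$|D^2u_j(0)|\to\infty$.

\item \label{sharp2} Let $f\in C^\infty(\mathbb R^n)$ be any positive
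function that is not convex. There are $R>0$ and smooth convex solutions
$u_j$ of $F(D^2u_j)=f(Du_j)$, bounded in $C^1(B_R)$, with
$|D^2u_j(0)|\to\infty$.

\item \label{sharp3} For all $L,M\geq1$ there is a convex solution
$u\in C^2(B_1)$ of $F(D^2u)=f(x)$ with $|Du|\leq4M$ and
$|D^2u(0)|\geq e^{LM}$, where $c(n)\leq f\leq C(n)$ and $f$ has Lipschitz
constant at most $C(n)L$.
\end{enumerate}
\end{theo}

For example, if $\omega(t)=t\log^a(1/t)$ near $0$, with $a\geq0$, then the
estimate holds exactly when $a\leq1$. By part (\ref{sharp3}), the exponent
in \eqref{exp} has the optimal order when $L\geq M$. The equation
$\sigma_2(D^2u)=f$, which corresponds to $l=0$, behaves differently:
there H\"older continuity of $f$ suffices, by Chen, Zhou and Zhu
\cite{CZZ}.

Theorem~\ref{main} also gives regularity of weak solutions.

\begin{coro}
\label{visc} Let $\Omega\subset\mathbb R^n$ be open, and let $f(x,u)>0$
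have locally a H\"older modulus satisfying \eqref{osgood}. Then every
continuous viscosity solution of $F(D^2u)=f(x,u)$ in $\Omega$ is a
classical admissible solution with locally H\"older continuous second
derivatives.
\end{coro}

The proof of Theorem~\ref{main} runs as follows. The concavity
inequalities of \cite{Tsai,LiWu1,DZ} control the terms produced by
differentiating the equation twice. We do not differentiate the equation,
and use an \emph{increment inequality} instead: raising one eigenvalue
from a large value $\xi$ to $\kappa$ raises $\sigma_k/\sigma_{k-1}$ by at
least $c(1/\xi-1/\kappa)$, whatever the signs of the other eigenvalues.

We then compare the change in the slope of $u$ along a segment of length
$t$ with a barrier $\varphi(t)$. The increment inequality excludes a
positive maximum of the difference, provided that
\[
\frac1{\varphi'(t)}-\frac t{\varphi(t)}\geq C\omega(t).
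\]
The Osgood condition allows a solution of this differential inequality to
rise from $0$ to $2M$ with $\varphi'(0)<\infty$.

\begin{rema}
Maximum principles for three collinear points go back to Korevaar
\cite{K}, and the use of concave barriers in regularity estimates to Ishii
and Lions \cite{IL}. The earlier work closest in method is that of Hung,
Liu and Trudinger \cite{HLT}. They use a three-point maximum principle to
obtain interior second derivative estimates, in particular for the
$\sigma_2$ equation, without differentiating the equation. Reducing
$l=k-2$ to $l=k-1$ by adding one eigenvalue is a device from \cite{LiWu1};
see also \cite{DZ,QY}.
\end{rema}

Section~2 recalls the standard facts we need, and Section~3 proves the
increment inequality. In Section~4 we reduce Theorem~\ref{main} to the
existence of a barrier, which is constructed in Section~5. Section~6
contains a gradient estimate and the proof of Corollary~\ref{visc}.
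Theorem~\ref{sharp} is proved in Section~7.

\section{Preliminaries}

For $2\leq k\leq N$, let
\[
\Gamma_k=\{\lambda\in\mathbb R^N:\sigma_j(\lambda)>0,\ 1\leq j\leq k\},
\qquad q=\frac{\sigma_k}{\sigma_{k-1}}.
\]
We only use $N=n$ and $N=n+1$. We set $\sigma_0=1$, and $\sigma_j=0$ if
$j$ exceeds the number of variables. The same notation is applied to
symmetric matrices through their eigenvalues, and we write
$X(v,w)=v^TXw$. For the next lemma, see \cite{CNS,T}.

\begin{lemm}
\label{standard} The set $\Gamma_k$ is an open convex cone of symmetric
matrices. For $0\leq j<k$, the function $(\sigma_k/\sigma_j)^{1/(k-j)}$ is
concave on $\Gamma_k$ and has positive definite derivative. If
$X\in\Gamma_k$ and $Y\geq X$, then $Y\in\Gamma_k$. If
$(s,\nu)\in\Gamma_k$ with $\nu\in\mathbb R^{N-1}$, then $\sigma_j(\nu)>0$
for $0\leq j\leq k-1$.
\end{lemm}

For any real vector, Newton's inequality implies
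\begin{equation}
\sigma_k\sigma_{k-2}\leq\frac{k-1}{k}\sigma_{k-1}^2. \label{newton}
\end{equation}
In particular, $q\leq F$ on $\Gamma_k$. Since
$|X|^2=\sigma_1^2-2\sigma_2$, every admissible function satisfies
\begin{equation}
|D^2u|\leq\Delta u. \label{trace}
\end{equation}

\begin{lemm}
\label{shift} Let $X\in\Gamma_k$ be an $N\times N$ matrix, $N\leq n+1$.
\begin{enumerate}
\item \label{shift1} $q(X+\varepsilon I)\leq q(X)+n\varepsilon$ for all
$\varepsilon\geq0$.

\item \label{shift2} Let $N=n$, and let $X'$ be obtained by deleting the
first row and column of $X$. If $\xi\geq X_{11}$, then
$\diag(\xi,X')\in\Gamma_k$ and $F(\diag(\xi,X'))\geq F(X)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first statement follows from
\[
\frac{d}{d\varepsilon}q(X+\varepsilon I)
=(N-k+1)-(N-k+2)\frac{\sigma_k\sigma_{k-2}}{\sigma_{k-1}^2}\leq n.
\]
For the second, let $S=\diag(-1,1,\ldots,1)$. Then $SXS$ has the same
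eigenvalues as $X$, and
$\frac12(X+SXS)=\diag(X_{11},X')\leq\diag(\xi,X')$. Now apply
Lemma~\ref{standard}.
\end{proof}

Finally, if $\omega$ is a modulus, then $\omega(t)/t$ is nonincreasing.
Hence $\omega$ is subadditive, and $\omega(at)\leq a\omega(t)$ for
$a\geq1$.

\section{An increment inequality}

In this section, we estimate how much the operator grows when a single
eigenvalue is increased.

\subsection{The quotient $\sigma_k/\sigma_{k-1}$}

\begin{lemm}
\label{scalar} Let $(\xi,\nu)\in\Gamma_k$, where $\nu\in\mathbb R^{N-1}$,
and let $\kappa\geq\xi$.
\begin{enumerate}
\item \label{scalar1} If $0<m\leq\min\{\xi,q(\xi,\nu)\}$, then
\[
q(\kappa,\nu)-q(\xi,\nu)\geq\frac{m^2}{4k}
\left(\frac1\xi-\frac1\kappa\right).
\]

\item \label{scalar2} If $\kappa\leq0$, then
$q(\kappa,\nu)-q(\xi,\nu)\geq(\kappa-\xi)/k$.
\end{enumerate}
\end{lemm}

\begin{proof}
Set
\[
a=\frac{\sigma_{k-1}(\nu)}{\sigma_{k-2}(\nu)},\qquad
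b=a^2-\frac{\sigma_k(\nu)}{\sigma_{k-2}(\nu)}.
\]
By Lemma~\ref{standard} and \eqref{newton}, $a>0$ and $b\geq a^2/k$. For
$s\geq\xi$, we have $s+a=\sigma_{k-1}(s,\nu)/\sigma_{k-2}(\nu)>0$ and
\[
q(s,\nu)=\frac{s\sigma_{k-1}(\nu)+\sigma_k(\nu)}
{s\sigma_{k-2}(\nu)+\sigma_{k-1}(\nu)}=a-\frac{b}{s+a}.
\]
Therefore,
\[
q(\kappa,\nu)-q(\xi,\nu)=\frac{b(\kappa-\xi)}{(\xi+a)(\kappa+a)}
\geq\frac{\kappa-\xi}{k}\cdot\frac a{\xi+a}\cdot\frac a{\kappa+a}.
\]
In case (\ref{scalar1}), $a>q(\xi,\nu)\geq m$, so that
$a/(s+a)\geq m/(s+m)\geq m/(2s)$ for $s=\xi,\kappa$. In case
(\ref{scalar2}), the last two factors are at least $1$.
\end{proof}

\subsection{The matrix form}

\begin{lemm}
\label{matrix} Let $X,Z\in\Gamma_k$ be $n\times n$ matrices with
$F(X),F(Z)\geq m>0$. Let $e$ be a unit vector, $m\leq\xi\leq\kappa$, and
$\varepsilon\geq0$. Suppose that $X(e,e)\leq\xi$, and that
\begin{equation}
Z(w,w)+\varepsilon|w|^2\geq X(v,v)+\kappa s^2 \label{block}
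\end{equation}
whenever $w=v+se$ with $v\perp e$ and $s\in\mathbb R$. Then
\begin{equation*}
\big(F(Z)-F(X)\big)_++n\varepsilon\geq\frac{m^2}{4k}
\left(\frac1\xi-\frac1\kappa\right).
\end{equation*}
\end{lemm}

\begin{proof}
We may take $e=e_1$. Then \eqref{block} says that
$Z+\varepsilon I\geq\diag(\kappa,X')$. Let $\nu$ be the vector of
eigenvalues of $X'$, and set
\[
g=\min\{F(X),F(Z)\}\geq m,\qquad
d=\frac{m^2}{4k}\left(\frac1\xi-\frac1\kappa\right).
\]
We must show that $F(Z)+n\varepsilon\geq g+d$. By
Lemma~\ref{shift}(\ref{shift2}), $(\xi,\nu)\in\Gamma_k$ and
$F(\xi,\nu)\geq g$.

If $l=k-1$, then $F=q$. Lemmas~\ref{shift}(\ref{shift1}) and
\ref{scalar}(\ref{scalar1}) give
\[
F(Z)+n\varepsilon\geq q(Z+\varepsilon I)\geq q(\kappa,\nu)\geq g+d.
\]

Now let $l=k-2$. If $\lambda\in\Gamma_k\subset\mathbb R^n$ and $s>0$, then
$(\lambda,s)\in\Gamma_k\subset\mathbb R^{n+1}$ and
\[
q(\lambda,s)-s=\frac{\sigma_{k-2}(\lambda)\big(F(\lambda)^2-s^2\big)}
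{\sigma_{k-1}(\lambda)+s\sigma_{k-2}(\lambda)}.
\]
Hence $q(\xi,\nu,g)\geq g$, and the matrix $\widehat Z=\diag(Z,F(Z))$
satisfies $q(\widehat Z)=F(Z)$. Since
$\widehat Z+\varepsilon I\geq\diag(\kappa,X',g)$, the same two lemmas with
$N=n+1$ give
\[
F(Z)+n\varepsilon\geq q(\widehat Z+\varepsilon I)\geq q(\kappa,\nu,g)
\geq g+d. \qedhere
\]
\end{proof}

\section{Reduction to a differential inequality}

Let $u$ and $f$ be as in Theorem~\ref{main}. Define the modulus
\begin{equation}
\eta(t)=K\omega(t)+20nMt, \label{eta}
\end{equation}
where $K=1$ if $f$ depends only on $x$, and $K=4M$ otherwise. This section
proves the following reduction.

\begin{lemm}
\label{reduction} Let $0<t_0\leq\frac14$, and let
$\varphi\in C^1([0,t_0])\cap C^2((0,t_0])$ be concave, with
\begin{equation}
\varphi(0)=0,\qquad\varphi(t_0)\geq2M,\qquad2\varphi'\geq m.
\label{side}
\end{equation}
Suppose that
\begin{equation}
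\frac1{\varphi'(t)}-\frac t{\varphi(t)}>\frac{8k}{m^2}\,\eta(t),
\qquad0<t\leq t_0. \label{key}
\end{equation}
Then $|D^2u(0)|\leq2n\varphi'(0)$.
\end{lemm}

\subsection{The three-point function}

For $|z|\leq\frac12$, $|h|\leq t_0$ and $0\leq\theta\leq1$, write
\[
x=z+(1-\theta)h,\qquad y=z-\theta h,\qquad t=|h|,\qquad
P=\varphi(t)+8M|z|^2.
\]
Thus $x,y\in\overline B_{3/4}$ and $z=\theta x+(1-\theta)y$. Define
\begin{equation*}
G(z,h,\theta)=\theta u(x)+(1-\theta)u(y)-u(z)-\theta(1-\theta)\,tP.
\end{equation*}

It suffices to show that $G\leq0$. Indeed, take $z=0$, $\theta=\frac12$
and $h=te$, where $e$ is any unit vector. Then $G\leq0$ gives
\[
\frac{t^2}8u_{ee}(0)+o(t^2)\leq\frac t4\varphi(t).
\]
Hence $u_{ee}(0)\leq2\varphi'(0)$, and Lemma~\ref{reduction} follows from
\eqref{trace}.

Suppose, then, that the maximum of $G$ is positive. We have $G=0$ if $h=0$
or $\theta\in\{0,1\}$. Since $|Du|\leq M$,
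\[
G\leq\theta(1-\theta)\,t\,(2M-P),
\]
and $P\geq2M$ if $|z|=\frac12$ or $t=t_0$. The maximum is therefore
attained at a point with
\[
|z|<\tfrac12,\qquad0<t<t_0,\qquad0<\theta<1.
\]
In the rest of this section we work at this point, and we set
\begin{gather*}
e=\frac ht,\qquad\bar p=\theta Du(x)+(1-\theta)Du(y),\\
X=\theta D^2u(x)+(1-\theta)D^2u(y),\qquad Z=D^2u(z).
\end{gather*}

\subsection{Derivatives at the maximum}

\paragraph{\textbf{First derivatives.}}

Since $\partial_\theta x=\partial_\theta y=-h$, we have
\begin{align*}
G_h&=\theta(1-\theta)\big(Du(x)-Du(y)-(P+t\varphi')e\big),\\
G_z&=\bar p-Du(z)-16M\theta(1-\theta)\,tz,\\
G_\theta&=u(x)-u(y)-\bar p\cdot h-(1-2\theta)\,tP.
\end{align*}
The conditions $G_h=0$ and $G_z=0$ give
\begin{equation}
Du(x)-Du(y)=(P+t\varphi')e,\qquad|\bar p-Du(z)|\leq2Mt. \label{first}
\end{equation}

\paragraph{\textbf{Second derivatives.}}

We keep $h$ fixed. Using $\partial_\theta\bar p=Du(x)-Du(y)-Xh$ and
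\eqref{first}, we find
\begin{align*}
G_{\theta\theta}&=X(h,h)-2\big(Du(x)-Du(y)\big)\cdot h+2tP
=t^2\big(X(e,e)-2\varphi'\big),\\
G_{z\theta}&=(P+t\varphi')e-tXe-16M(1-2\theta)\,tz,\\
G_{zz}&=X-Z-16M\theta(1-\theta)\,tI.
\end{align*}
From $G_{\theta\theta}\leq0$ we obtain
\begin{equation}
X(e,e)\leq2\varphi'(t). \label{upper}
\end{equation}

Next, let $w=v+se$ with $v\perp e$. We vary $(z,\theta)$ in the direction
$(w,s/t)$, so that $x$ and $y$ both move with velocity $v$. Since
\[
X(w,w)-2sX(e,w)+s^2X(e,e)=X(v,v),
\]
we have
\begin{align*}
0&\geq G_{zz}(w,w)+\frac{2s}tG_{z\theta}\cdot w
+\frac{s^2}{t^2}G_{\theta\theta}\\
&=X(v,v)-Z(w,w)+\frac{2P}ts^2-16M\theta(1-\theta)\,t|w|^2
-32M(1-2\theta)\,s\,z\cdot w.
\end{align*}
Here $16\theta(1-\theta)\leq4$, and
\[
\frac{2P}t=\frac{2\varphi}t+\frac{16M|z|^2}t,\qquad
32M|s||z||w|\leq\frac{16M|z|^2}ts^2+16Mt|w|^2.
\]
Therefore,
\begin{equation}
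Z(w,w)+20Mt|w|^2\geq X(v,v)+\frac{2\varphi(t)}ts^2. \label{lower}
\end{equation}

\subsection{Use of the equation}

By Lemma~\ref{standard}, $X\in\Gamma_k$ and
\[
F(X)\geq\theta f(x,u(x),Du(x))+(1-\theta)f(y,u(y),Du(y))\geq m.
\]
If $f=f(x)$, this gives $F(X)\geq F(Z)-\omega(t)$. In general, we have
$|x-z|+|u(x)-u(z)|\leq2Mt$, and likewise for $y$. The convexity of $f$ in
$p$ and \eqref{first} then give
\begin{align*}
F(X)&\geq\theta f(z,u(z),Du(x))+(1-\theta)f(z,u(z),Du(y))-\omega(2Mt)\\
&\geq f(z,u(z),\bar p)-\omega(2Mt)\\
&\geq F(Z)-2\omega(2Mt).
\end{align*}
In both cases,
\begin{equation}
F(Z)-F(X)\leq K\omega(t). \label{loss}
\end{equation}

Now set
\[
\xi=2\varphi'(t),\qquad\kappa=\frac{2\varphi(t)}t,\qquad
\varepsilon=20Mt.
\]
By \eqref{side} and the concavity of $\varphi$, we have
$m\leq\xi\leq\kappa$. By \eqref{upper} and \eqref{lower},
Lemma~\ref{matrix} applies. Together with \eqref{loss}, it yields
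\[
\eta(t)=K\omega(t)+20nMt\geq\frac{m^2}{8k}
\left(\frac1{\varphi'(t)}-\frac t{\varphi(t)}\right).
\]
This contradicts \eqref{key}. Hence $G\leq0$, and Lemma~\ref{reduction}
is proved.

\section{Construction of the barrier}

We now complete the proof of Theorem~\ref{main}. For a modulus $\omega$,
write
\[
\widetilde\omega(t)=\int_0^t\frac{\omega(s)}s\,ds.
\]

\subsection{The Osgood condition}

\begin{lemm}
\label{dini} If $\omega$ is a H\"older modulus satisfying \eqref{osgood},
then $\widetilde\omega$ is finite and
\begin{equation}
\int_0^1\frac{dt}{\widetilde\omega(t)}=\infty. \label{osgood2}
\end{equation}
\end{lemm}

\begin{proof}
Let $0<t\leq1$ and $\tau=t^{1/\alpha}\leq t$. We split the integral
defining $\widetilde\omega(t)$ at $\tau$. Since $\omega(s)/s$ is
nonincreasing,
\[
\widetilde\omega(t)\leq\frac{C_0}\alpha t+t\,\frac{\omega(\tau)}\tau
\leq Ct\,\frac{\omega(\tau)}\tau,\qquad C=1+\frac{C_0}{\alpha\omega(1)}.
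\]
As $dt/t=\alpha\,d\tau/\tau$, we obtain
\[
\int_0^1\frac{dt}{\widetilde\omega(t)}
\geq\frac\alpha C\int_0^1\frac{d\tau}{\omega(\tau)}=\infty. \qedhere
\]
\end{proof}

\subsection{The general case}

Let $\eta$ be given by \eqref{eta}, and set $\Lambda=32k/m^2$. Since
$t\leq\omega(t)/\omega(1)$ on $[0,1]$, we have $\eta\leq C\omega$ there.
Thus \eqref{osgood2} also holds for $\widetilde\eta$. We first choose
$t_0\in(0,\frac14]$ and then, by monotone convergence,
$\mu\in(0,\frac1m]$ such that
\begin{equation}
\Lambda\widetilde\eta(t_0)\leq\frac1m,\qquad
\int_0^{t_0}\frac{ds}{\mu+\Lambda\widetilde\eta(s)}\geq2M. \label{mu}
\end{equation}
Define
\[
\psi(t)=\mu+\Lambda\widetilde\eta(t),\qquad
\varphi(t)=\int_0^t\frac{ds}{\psi(s)}.
\]
The function $\psi$ is increasing and at most $2/m$ on $[0,t_0]$. Hence
$\varphi$ is concave and satisfies \eqref{side}.

By the Cauchy--Schwarz inequality, $t^2\leq\varphi(t)\int_0^t\psi$.
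Therefore,
\begin{align*}
\frac1{\varphi'(t)}-\frac t{\varphi(t)}
&\geq\psi(t)-\frac1t\int_0^t\psi(s)\,ds
=\frac1t\int_0^ts\psi'(s)\,ds\\
&=\frac\Lambda t\int_0^t\eta(s)\,ds
\geq\frac\Lambda2\eta(t)=\frac{16k}{m^2}\eta(t),
\end{align*}
where we used $\eta(s)\geq s\eta(t)/t$. This proves \eqref{key}, and
Lemma~\ref{reduction} gives
\begin{equation}
|D^2u(0)|\leq\frac{2n}\mu. \label{final}
\end{equation}
Estimate \eqref{est} follows.

\subsection{The Lipschitz case}

If $f=f(x)$ has Lipschitz constant $L$, take $\omega(t)=(L+1)t$. Then
$\Lambda\widetilde\eta(t)=At$, where $A=\Lambda(L+1+20nM)$. The conditions
\eqref{mu} hold with
\[
t_0=\min\left\{\frac14,\frac1{mA}\right\},\qquad\mu=At_0e^{-2MA},
\]
because the integral there equals $A^{-1}\log(1+At_0/\mu)$. Since
$At_0\geq\min\{\Lambda/4,1/m\}$, estimate \eqref{exp} follows from
\eqref{final}. Theorem~\ref{main} is proved.

\begin{rema}
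The H\"older bound on $\omega$ is used only in Lemma~\ref{dini}, so
Theorem~\ref{main} holds for every modulus satisfying \eqref{osgood2}. We
do not determine the exact condition for moduli that obey no H\"older
bound. We also do not know whether the exponent $M^2$ in \eqref{exp} is
optimal when $f$ is constant.
\end{rema}

\section{Regularity of viscosity solutions}

\subsection{A gradient estimate}

The interior gradient estimate of Chen \cite{Chen} involves the first
derivatives of $f$. We need a version that does not, and we obtain it by
the two-point method of \cite{IL}.

\begin{lemm}
\label{gradient} Let $u\in C^2(B_1)$ be bounded and admissible, with
$F(D^2u)\leq m_1$. Then
\[
|Du(0)|\leq\frac k4\left(m_1+8n\osc_{B_1}u\right).
\]
\end{lemm}

\begin{proof}
Let $U=\osc_{B_1}u$ and $\delta=k(m_1+8nU)\geq32U$. For $|y|\leq\frac12$
and $t=|x-y|\leq\frac14$, set
\[
W(x,y)=u(x)-u(y)-\delta\left(\frac t4-\frac{t^2}2\right)-4U|y|^2.
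\]
Then $W\leq0$ if $|y|=\frac12$ or $t\in\{0,\frac14\}$. Suppose that $W$
has a positive maximum, which must be interior. Choose coordinates so that
$x-y=te_1$ at that point, and let $X=D^2u(x)$, $Y=D^2u(y)$.

Moving $x$ along $e_1$ gives $X_{11}\leq-\delta$. Moving $x$ with velocity
$v\perp e_1$ and $y$ with velocity $w=v+se_1$ gives
\[
X(v,v)-Y(w,w)+\delta s^2-8U|w|^2\leq0.
\]
In particular, $Y+8UI\geq\diag(0,X')$. Let $\nu$ be the vector of
eigenvalues of $X'$. By Lemma~\ref{shift}(\ref{shift2}),
$(-\delta,\nu)\in\Gamma_k$. Since $q\leq F$,
Lemmas~\ref{shift}(\ref{shift1}) and \ref{scalar}(\ref{scalar2}) give
\[
\frac\delta k\geq q(Y)+8nU\geq q(0,\nu)
\geq q(-\delta,\nu)+\frac\delta k>\frac\delta k,
\]
a contradiction. Hence $W\leq0$. Taking $y=0$ and $x\to0$, we obtain
$|Du(0)|\leq\delta/4$.
\end{proof}

\subsection{Proof of Corollary~\ref{visc}}

A continuous function $u$ is a viscosity solution if, for every admissible
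test function $\phi$, we have $F(D^2\phi)\geq f(x,u)$ at local maxima of
$u-\phi$ and $F(D^2\phi)\leq f(x,u)$ at local minima.

Set $g(x)=f(x,u(x))$, and fix a ball $B\Subset\Omega$. Let $g_j$ and
$\phi_j$ be mollifications of $g$ and $u$. By
\cite[Theorem~1.1]{T}, the Dirichlet problem for $\sigma_k/\sigma_l$ in a
ball, with smooth positive right-hand side and smooth boundary values, has
an admissible solution in $C^3(\overline B)$. Let $u_j$ solve
\[
F(D^2u_j)=g_j\quad\text{in }B,\qquad u_j=\phi_j\quad\text{on }\partial B.
\]
The $u_j$ are uniformly bounded, from above by subharmonicity and from
below by comparison with a paraboloid. Choose $\delta_j\to0$ with
\[
(1-\delta_j)g_j<g<(1+\delta_j)g_j\quad\text{in }\overline B.
\]
By the definition above, $u-(1-\delta_j)u_j$ has no interior maximum and
$u-(1+\delta_j)u_j$ has no interior minimum. Hence $u_j\to u$ uniformly.

Our estimates apply in any ball after the rescaling $r^{-2}u_j(x_0+rx)$.
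Lemma~\ref{gradient} bounds $Du_j$ locally uniformly in $B$. Since $B$ is
arbitrary, $u$ is locally Lipschitz in $\Omega$. Consequently, $g$ and the
$g_j$ have locally a common H\"older modulus satisfying \eqref{osgood}.
Theorem~\ref{main} now bounds $D^2u_j$ locally uniformly.

Locally, the Hessians $D^2u_j$ therefore lie in a set of the form
\[
\mathcal K=\{X\in\Gamma_k:|X|\leq C,\ F(X)\geq m\}.
\]
This set is compact, since $F\leq C(n)\sigma_k^{1/k}$ by Maclaurin's
inequality. On $\mathcal K$, the operator $F$ agrees with
$X\mapsto\min_{Y\in\mathcal K}\operatorname{tr}(DF(Y)X)$, which is concave
and uniformly elliptic. The $g_j$ are uniformly H\"older continuous, so
the Evans--Krylov theorem and Caffarelli's Schauder estimate
\cite[Theorems~6.6 and~8.1]{CC} give local $C^{2,\beta}$ bounds for $u_j$,
for some $\beta>0$. The corollary follows by letting $j\to\infty$.

\section{Sharpness of the conditions}

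In this section we prove Theorem~\ref{sharp}. Related examples appear in
\cite{Zhou2} for the Lagrangian mean curvature equation with H\"older
phase, and in \cite{Fung} for particular right-hand sides $f(Du)$.

\subsection{The modulus of continuity}

Write $x=(x_1,x')$. Given a continuous function $\tau:[-1,1]\to(0,2]$, let
\begin{equation*}
u(x)=\phi(x_1)+\frac12|x'|^2,\qquad\phi''=\frac1\tau,\qquad
\phi(0)=\phi'(0)=0.
\end{equation*}
Then $D^2u>0$ and $F(D^2u)=\Theta(\tau(x_1))$, where
\[
\Theta(\tau)=\left(\frac{\binom{n-1}{k-1}+\tau\binom{n-1}{k}}
{\binom{n-1}{l-1}+\tau\binom{n-1}{l}}\right)^{\frac1{k-l}}.
\]
Because $l\geq1$, the function $\Theta$ is smooth and positive on the
closed interval $[0,2]$.

Suppose that \eqref{osgood} fails. Fix $c>0$ with $c\,\omega(2)\leq1$ and
$c\max_{[0,2]}|\Theta'|\leq1$. For $0<\varepsilon<1$, let
$\zeta_\varepsilon\geq0$ be an even mollifier supported in
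$[-\varepsilon,\varepsilon]$, and take
\[
\tau=\varepsilon+c\,\omega(|\cdot|)*\zeta_\varepsilon.
\]
Then $u$ is smooth, and $\Theta(\tau(x_1))$ has modulus $\omega$ by
subadditivity. Since $\omega$ is nondecreasing and $\zeta_\varepsilon$ is
even, $\tau(s)\geq\frac c2\omega(|s|)$. Hence
\[
|Du|\leq1+\frac2c\int_0^1\frac{dt}{\omega(t)},\qquad
u_{11}(0)\geq\frac1{\varepsilon+c\,\omega(\varepsilon)}.
\]
Letting $\varepsilon\to0$ proves part (\ref{sharp1}).

\subsection{The exponential bound}

In the same construction, take
\[
\tau(s)=e^{-LM}+\min\{L|s|,1\}.
\]
Then $f=\Theta(\tau(x_1))$ has the required bounds, $u_{11}(0)=e^{LM}$,
and
\[
|Du|\leq2+\frac1L\log\left(1+e^{LM}\right)\leq4M.
\]
This proves part (\ref{sharp3}).

\subsection{Convexity in the gradient}

Let $f=f(p)$ be smooth, positive and not convex. After rotating the
coordinates and adding a linear function to $u$, we may assume that
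$f_{11}(0)<0$. As in \cite{Fung}, we work with the Legendre transform $v$
of $u$. The equation for $v$ is
\begin{equation}
H(D^2v)=f(p),\qquad
H=\left(\frac{\sigma_{n-k}}{\sigma_{n-l}}\right)^{\frac1{k-l}},
\label{dual}
\end{equation}
since $H(A)=F(A^{-1})$ for $A>0$.

On $\Gamma_{n-l}$, the function $H$ is smooth and homogeneous of degree
$-1$. Its derivative is negative definite, because $1/H$ is either
$\sigma_1$ or one of the operators in Lemma~\ref{standard}. Since
$l\geq1$, the matrix $A_0=c\diag(0,1,\ldots,1)$ belongs to
$\Gamma_{n-l}$ for $c>0$. Choose $c$ so that $H(A_0)=f(0)$. We have
$DH(A_0)=-\diag(a_1,\ldots,a_n)$ with $a_i>0$, and homogeneity gives
\begin{equation}
c\sum_{j\geq2}a_j=f(0),\qquad D^2H(A_0)[A_0,A_0]=2f(0). \label{euler}
\end{equation}

\medskip
\paragraph{\textbf{An approximate solution.}}

Set
\[
\beta=-\frac{f_1(0)}{f(0)},\qquad
\gamma=-\frac{f_{11}(0)}{2\sum_{i}a_i}>0,
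\]
and
\[
Q(p)=\frac c2(1+\beta p_1)|p'|^2+\frac\gamma{12}p_1^4
+\frac{\gamma+c\beta^2}2p_1^2|p'|^2.
\]
Then $D^2Q(0)=A_0$ and $\partial_1D^2Q(0)=\beta A_0$. By \eqref{euler},
the function $E=H(D^2Q)-f$ satisfies $E(0)=0$ and
\begin{align*}
E_1(0)&=-\beta f(0)-f_1(0)=0,\\
E_{11}(0)&=-2\gamma\sum_ia_i-2c\beta^2\sum_{j\geq2}a_j+2\beta^2f(0)
-f_{11}(0)=0.
\end{align*}
Thus
\begin{equation}
E(p_1,0)=O(|p_1|^3). \label{axis}
\end{equation}

For small $\varepsilon\geq0$, we choose a polynomial $R_\varepsilon$ of
degree at most two such that
\begin{equation}
Q_\varepsilon=Q+\frac\varepsilon2p_1^2+p_n^2R_\varepsilon
\quad\text{satisfies}\quad H(D^2Q_\varepsilon)-f=O(|p|^3). \label{approx}
\end{equation}
Since $a_n>0$, the implicit function theorem determines the constant term
$R_\varepsilon(0)$, with $R_0(0)=0$. Let $\mathcal L_\varepsilon$ be the
linearization of $H$ at the diagonal matrix $D^2Q_\varepsilon(0)$. The map
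$R\mapsto\mathcal L_\varepsilon(p_n^2R)$ is injective on homogeneous
polynomials of a given degree, as one sees from the lowest power of $p_n$
in $R$. It is therefore invertible. Hence the terms of degree one and two
in \eqref{approx} successively determine the corresponding parts of
$R_\varepsilon$, and these depend continuously on $\varepsilon$.

On the $p_1$-axis, $D^2(p_n^2R_0)=2R_0\,e_n\otimes e_n$. Comparing
\eqref{axis} with \eqref{approx} and using $a_n>0$, we obtain
$R_0(p_1,0)=O(|p_1|^3)$. Since $R_0$ has degree at most two,
\begin{equation}
R_0(p_1,0)\equiv0. \label{vanish}
\end{equation}

\medskip
\paragraph{\textbf{An exact solution.}}

Let $\mathcal C^j$ be the space of functions in
$C^{j,1/2}(\overline B_1)$ whose derivatives of order at most $j$ vanish
at $0$. The operator $\mathcal L_0=-\sum_ia_i\partial_i^2$ has a bounded
right inverse $T:\mathcal C^2\to\mathcal C^4$. To construct it, solve the
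Dirichlet problem with zero boundary values and subtract the Taylor
polynomial of degree four at $0$, which $\mathcal L_0$ annihilates.

For small $\varepsilon,r\geq0$ and small $w\in\mathcal C^4$, define
\[
\mathcal N(w)(y)=H\big(D^2Q_\varepsilon(ry)+D^2w(y)\big)-f(ry).
\]
By \eqref{approx}, $\mathcal N(w)\in\mathcal C^2$ and
$\|\mathcal N(0)\|_{\mathcal C^2}\leq Cr^3$, uniformly in $\varepsilon$.
Moreover, $D\mathcal N(w)\to\mathcal L_0$ in operator norm as
$(\varepsilon,r,w)\to0$. For small $\varepsilon$ and $r$, the map
$g\mapsto g-\mathcal N(Tg)$ is therefore a contraction, with constant
$\frac12$, of a fixed small ball in $\mathcal C^2$. Its fixed point gives
$w=Tg$ with $\mathcal N(w)=0$ and $\|w\|_{\mathcal C^4}\leq Cr^3$. Thus
\[
v(p)=Q_\varepsilon(p)+r^2w(p/r)
\]
solves \eqref{dual} in $\overline B_r$, and
$|D^2v-D^2Q_\varepsilon|\leq Cr|p|^2$. By elliptic regularity, $v$ is
smooth in $B_r$.

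\medskip
\paragraph{\textbf{Convexity of the solution.}}

Let $o(1)$ denote quantities that tend to zero, uniformly in
$\overline B_r$, as $(\varepsilon,r)\to0$. By \eqref{vanish}, for
$i,j\geq2$,
\begin{align*}
v_{11}&=\varepsilon+\gamma|p|^2+c\beta^2|p'|^2+o(1)|p|^2,\\
v_{1j}&=c\beta p_j+o(1)|p|,\qquad v_{ij}=c\,\delta_{ij}+o(1).
\end{align*}
The Schur complement of the lower-right block of $D^2v$ is therefore
$\varepsilon+(\gamma+o(1))|p|^2$. Hence we can fix $r>0$ and $c'>0$ such
that, for all small $\varepsilon>0$,
\[
D^2v\geq c'(\varepsilon+|p|^2)I\quad\text{in }\overline B_r.
\]

Since $Dv(0)=0$, it follows that $Dv(p)\cdot p\geq c'|p|^4/3$. If
$|x|<R:=c'r^3/3$, the function $x\cdot p-v(p)$ thus attains its maximum
over $\overline B_r$ at an interior point. The Legendre transform $u$ of
$v$ is then smooth and convex in $B_R$, and it satisfies
\[
F(D^2u)=f(Du),\qquad u(0)=0,\qquad|Du|<r,\qquad
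u_{11}(0)=\frac1\varepsilon.
\]
Since $r$ and $R$ do not depend on $\varepsilon$, this proves part
(\ref{sharp2}) and completes the proof of Theorem~\ref{sharp}.

\end{document}
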